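\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cov}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dn}[1]{[\![#1]\!]}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title[Slowly decaying random potentials]{Wave operators and dispersive estimates for slowly decaying random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

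\begin{abstract}
Let $V$ be an isotropic Gaussian field on $\R^3$ multiplied by a weight of size $|x|^{-\alpha}$. For $\alpha>\frac12$ and arbitrary coupling we prove that, almost surely, $H=-\Delta+V$ obeys the free $L^1\to L^\infty$ decay estimate at positive energies. Its wave operators are complete, and on compact intervals of positive energies they are bounded on $L^p$ for $|\frac1p-\frac12|<\frac{2\alpha-1}{6}$. If $\alpha>1$, the decay estimate holds on the entire continuous subspace. This last statement fails for $\alpha<1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns $H=-\Delta+V$ in three dimensions, its wave operators
\[
W_\pm=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad H_0=-\Delta,
\]
and the dispersive estimate
\begin{equation}\label{eq:disp}
\|e^{-itH}P_c\|_{L^1\to L^\infty}\les|t|^{-\frac32}.
\end{equation}
Yajima \cite{Y} proved that $W_\pm$ are bounded on every $L^p$ when $V$ decays rapidly and zero energy is regular, which implies \eqref{eq:disp}. Beceanu and Schlag \cite{BS1}, following \cite{B}, explained this by a structure formula which exhibits $W_\pm$ as a superposition of reflections and translations. They need decay of order $|x|^{-5/2-}$, or a small scaling invariant norm \cite{BS2}. The estimate \eqref{eq:disp} has also been proved directly, under successively weaker conditions \cite{JSS,RS1,G,BG}. This line of work ends at the scaling invariant rate $|x|^{-2}$. For general potentials it has to, since even the Strichartz estimates can fail for slower decay \cite{GVV}.

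Random potentials are known to do better in the $L^2$ theory. Bourgain \cite{Bo1,Bo2} showed on $\Z^2$ that decay $|x|^{-1/2-}$ suffices almost surely for existence and completeness of the wave operators away from the critical energies. Denisov \cite{D} obtained absolutely continuous spectrum in $\R^3$ at the same rate. See also \cite{RS2}, and the survey \cite{S}, which discusses Bourgain's theorem alongside the structure formula. We show that pointwise decay, and with it an $L^p$ theory of the wave operators, extends from $|x|^{-2}$ all the way to Bourgain's exponent.

Let $\eta$ be a centered real Gaussian field on $\R^3$ with
\[
\E\,\eta(x)\eta(y)=\cov(x-y),\qquad 0\ne\cov\in C_c^\infty(\R^3)\text{ radial}.
\]
Let $a>0$ satisfy $|\partial^\gamma a(x)|\le C_\gamma\la x\ra^{-\alpha-|\gamma|}$ for all $\gamma$, and set
\[
V=a\eta .
\]
No smallness is assumed. The derivatives of $V$ decay no faster than $V$, and for $\alpha\le 1$ the potential is in general not of short range.

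\begin{theorem}\label{thm:disp}
Let $\alpha>\frac12$. Almost surely, the following statements hold.
\begin{enumerate}
\item[(i)] The spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous. The kernel $G(\lambda;x,y)$ of $(H-\lambda^2-i0)^{-1}$ exists, and for every $\lambda_0>0$
\[
\sup_{\lambda\ge\lambda_0}\ \sup_{x\ne y}\ \big(|x-y|\,|G(\lambda;x,y)|+|\partial_\lambda G(\lambda;x,y)|\big)<\infty .
\]
\item[(ii)] If $\chi\in C^\infty(\R)$ is supported in $(0,\infty)$ and constant near $+\infty$, then
\[
\|e^{-itH}\chi(H)\|_{L^1\to L^\infty}\le C(V,\chi)\,|t|^{-\frac32},\qquad t\ne0.
\]
\item[(iii)] If $\alpha>1$, then \eqref{eq:disp} holds.
\end{enumerate}
\end{theorem}

By \cite{KT}, all Strichartz estimates follow for $e^{-itH}\chi(H)$, including the endpoint, and likewise for $e^{-itH}P_c$ if $\alpha>1$. The exponent in (iii) cannot be lowered.

\begin{prop}\label{prop:fail}
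If $a=\la x\ra^{-\alpha}$ with $\frac12<\alpha<1$, then \eqref{eq:disp} fails almost surely.
\end{prop}

\begin{theorem}\label{thm:wave}
Let $\alpha>\frac12$. Almost surely, $W_\pm$ exist and are complete, and for all $\chi\in C_c^\infty(0,\infty)$ and $1\le p\le\infty$
\begin{equation}\label{eq:range}
W_\pm\chi(H_0):L^p\to L^p\qquad\text{provided}\qquad \Big|\frac1p-\frac12\Big|<\frac{2\alpha-1}{6}.
\end{equation}
Moreover, $W_-f(x)=(2\pi)^{-3}\int e(x,\xi)\hat f(\xi)\,d\xi$ for $\hat f\in C_c(\R^3\setminus\{0\})$. Here $e$ is continuous, is bounded on $\R^3\times\{|\xi|\ge\lambda_0\}$ for each $\lambda_0>0$, solves $He=|\xi|^2e$, and satisfies $e(x,\xi)-e^{ix\cdot\xi}\to0$ as $|x|\to\infty$.
\end{theorem}

The range \eqref{eq:range} shrinks to $p=2$ at Bourgain's exponent and exhausts $(1,\infty)$ at the scaling invariant one. We know of no earlier $L^1\to L^\infty$ estimate, or $L^p$ bound on $W_\pm$ with $p\ne2$, for random potentials with $\alpha<2$.

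We expect $\alpha=\frac12$ to be the true threshold, since there the optical depth $\int^\infty r^{-2\alpha}dr$ becomes infinite. We also expect \eqref{eq:range} to be optimal, since the first Born term of the shell $|x|\simeq R$ has a kernel of typical size $R^{-1-\alpha}$. Neither assertion is proved here.

The proof has three main steps. First, we estimate the Born series in the Wiener algebra of the spectral parameter, as in \cite{BG,BS1}, but only after taking moments. Wick's rule produces graphs, and the self-energy insertions have to be treated separately, as is familiar from \cite{EY,Bo2,El}. They are not absolutely summable, and we control them by the classical eikonal approximation. What is left of any graph splits into three spanning trees, so that H\"older's inequality applies. Edge-disjoint trees are used for a related purpose in \cite{YYY}. Second, we sum the series by adding one dyadic shell $|x|\simeq R$ at a time, with a large complex coupling constant. Crude bounds that lose $R^\eps$ then turn into gains by Schwarz's lemma. Third, a transversality argument removes the spectral obstructions.

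\section{Function algebras and Green's functions}\label{sec:alg}

Fix $\lambda_0\ge0$, where $\lambda_0=0$ is permitted only if $\alpha>1$. Put
\[
J=\{\lambda\in\R:|\lambda|\ge\lambda_0\},\qquad
\alpha_0=\begin{cases}\frac12,&\lambda_0>0,\\ 1,&\lambda_0=0,\end{cases}\qquad \delta=\alpha-\alpha_0>0 .
\]
Let $B_R=\{|x|\le R\}$. Take $\vartheta\in C_c^\infty$ real, radial, supported in $B_1$ and equal to $1$ on $B_{1/2}$. The letters $r,R$ denote dyadic numbers $\ge1$, and
\[
V_R=\vartheta(\cdot/R)V,\qquad w_R=V_{2R}-V_R .
\]
Almost surely $\eta$ is smooth and $|\eta|+|\nabla\eta|\les\log(2+|x|)$. Thus $\|V-V_R\|_\infty\to0$ and $\|R^\delta w_R\|_{C^1}\les1$. Constants in almost sure statements may depend on the sample.

Let $\A(\R)$ be the algebra of functions $f(\lambda)=\int e^{i\lambda s}\mu(ds)$, normed by the total variation of $\mu$. Let $\A=\A(J)$ be the algebra of their restrictions to $J$. It contains $H^1(J)$, and therefore contains $1/\lambda$ if $\lambda_0>0$. Fix an even $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and write $\psi_\Lambda=\psi(\cdot/\Lambda)$. Time decay will be measured by the seminorm
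\[
[f]=\sup\ |t|^{\frac12}\Big|\int e^{-it\lambda^2}\phi(\lambda)f(\lambda)\,d\lambda\Big|,
\]
the supremum being over $t\ne0$ and over all $\phi$ in the unit ball of $\A(\R)$ with compact support in $J$. Then
\begin{equation}\label{eq:module}
[fg]\le\|f\|_\A\,[g],\qquad [1]\le\sqrt\pi .
\end{equation}
For a kernel $E=E(\lambda;x,y)$ we often suppress $\lambda$, and we set
\begin{gather*}
E^{(0)}(x,y)=\la x-y\ra E(x,y),\qquad E^{(1)}=\partial_\lambda E,\\
\tn{E}=\sup_{\lambda\in J,\,x,\,y}\big(|E^{(0)}|+|E^{(1)}|\big),\qquad
\dn{E}=\sup_{x,y}\big([E(x,y)]+[\partial_\lambda E(x,y)]\big).
\end{gather*}

Let $G_0(\lambda;x,y)=e^{i\lambda|x-y|}/(4\pi|x-y|)$. For a bounded, compactly supported, possibly complex $w$, we say that \emph{$G_w$ exists} if $I+G_0w$ is invertible on $L^\infty$ for all $\lambda\in J$. We then put $G_w=G_0-(I+G_0w)^{-1}G_0wG_0$. This kernel is symmetric. For real $w$ it satisfies $G_w(-\lambda)=\overline{G_w(\lambda)}$, and for $\lambda>0$ it is the kernel of $(H_0+w-\lambda^2-i0)^{-1}$.

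Suppose $P=G_w$ exists. Since $I+G_0(v+w)=(I+G_0w)(I+Pv)$, the kernel $\G=G_{v+w}$ exists if and only if $S=(I+Pv)^{-1}$ does. The resolvent identity then gives
\begin{gather}
S=I-\G v,\qquad \G=P-PvP+PvSPvP,\qquad \partial_\lambda\G=(I-\G v)\,\partial_\lambda P\,(I-v\G),\label{eq:res1}\\
\G=\sum_{l<n}(-Pv)^lP+(-1)^nPvX_nvP,\qquad X_n=S(Pv)^{n-3}PvP,\quad n\ge3.\label{eq:res2}
\end{gather}

\section{Deterministic bounds on the Born series}

The bounds in this section lose large powers of $R$. They only serve to dispose of very high energies and very distant points.

\begin{lemma}\label{lem:crude}
Let $m\ge1$, let $v_1,\dots,v_m$ be supported in $B_R$ with $\|v_i\|_{C^1}\le1$, and put $E=G_0v_1G_0\cdots v_mG_0$. With norms in $\A(\R)$, and for $j=0,1$, $\Lambda\ge1$, $L\ge 16R^4$,
\begin{enumerate}
\item[(a)] $\|E^{(j)}(x,y)\|\les R^{C}(\la x\ra^{-1}+\la y\ra^{-1})$;
\item[(b)] $\|(1-\psi_\Lambda)E^{(j)}(x,y)\|\les R^C\Lambda^{-1}$;
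\item[(c)] $\|\psi_\Lambda(E^{(j)}(x,y)-e^{i\lambda(|x|-L)}E^{(j)}(L\hat x,y))\|\les R^C\Lambda L^{-\frac12}$ if $|x|\ge L$ and $|y|\le L^{\frac12}$;
\item[(d)] $\|\psi_\Lambda(E^{(j)}(x,y)-E^{(j)}(x',y))\|\les R^C\Lambda L|x-x'|^{\frac12}$ if $x,y\in B_L$ and $|x-x'|\le1$.
\end{enumerate}
Here $C=C(m)$ and $\hat x=x/|x|$. The roles of $x$ and $y$ may be exchanged.
\end{lemma}

\begin{proof}
Part (a) follows from $\|G_0(x,y)\|\le|x-y|^{-1}$ and $\|\partial_\lambda G_0(x,y)\|\le1$.

For (b) let $d=|x-y|>0$; the case $d=0$ follows by continuity. We use spheroidal coordinates $z=z(\ell,\omega)$. Here $\ell=|x-z|+|z-y|$, and $\omega\in\Sph^2$ has axial component $(|z-y|-|z-x|)/d$ and the same azimuth as $z$. Since $dz=\frac12|x-z||z-y|\,d\ell\,d\omega$,
\[
G_0v_1G_0(x,y)=\frac1{32\pi^2}\int_{\Sph^2}\int_d^\infty e^{i\lambda\ell}v_1(z(\ell,\omega))\,d\ell\,d\omega .
\]
Each curve $\ell\mapsto z(\ell,\omega)$ is an arc of a hyperbola and has length $O(R)$ in $B_R$. The axial component of $\omega$ has gradient at most $2/\max(|z-x|,|z-y|)$. Hence the $\omega$ which contribute have measure $\les R/(R+|x|+|y|)$. Integrating by parts in $\ell$, we see that $\lambda G_0v_1G_0(x,y)$ is the Fourier transform of a measure of mass $\les R^2/(\la x\ra+\la y\ra)$. After composing with the remaining factors, $\lambda E(x,y)$ is the transform of a measure on $[0,|x|+|y|+2mR]$ of mass $\les R^C/(\la x\ra+\la y\ra)$. Now use $\|(1-\psi_\Lambda)\lambda^{-k}\|\les\Lambda^{-k}$.

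Finally write $E=G_0v_1E'$. Both $E'(\cdot,y)$ and $\partial_\lambda E'(\cdot,y)$ are $O(R^C)$ in $L^2(B_R;\A(\R))$. Part (d) follows by Cauchy--Schwarz. In (c) we have $|x-z|=|x|-\hat x\cdot z+O(R^2/L)$ for $z\in B_R$. So, up to the stated error,
\[
\psi_\Lambda E^{(j)}(x,y)=\frac{i^j}{4\pi}\psi_\Lambda\,e^{i\lambda|x|}\int e^{-i\lambda\hat x\cdot z}v_1(z)E'(z,y)\,dz,
\]
and the same holds with $L\hat x$ in place of $x$.
\end{proof}

In particular, let $w$ be supported in $B_R$ with $\|w\|_{C^1}\les1$. Then for an absolute $C$
\begin{equation}\label{eq:high}
|G_0wG_0|\les R^C\la\lambda\ra^{-1},\qquad\text{and}\qquad |G_w-G_0|\les R^C|\lambda|^{-1}\ \text{ if }|\lambda|\gg R^C .
\end{equation}

\section{Estimating the self-energy terms}\label{sec:self}

In this section and the next, $L\ge2$, and $\lea$ denotes an inequality up to a constant times a power of $\log L$. We say that a kernel $E$ is \emph{dressed} if
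\begin{equation}\label{eq:dressed}
\|E(x,y)\|_\A\lea(\la x\ra+\la y\ra)^{-1},\qquad \|\partial_\lambda E(x,y)\|_\A\lea1\qquad\text{for }|x|,|y|\les L .
\end{equation}
The following lemma gains a full power of $|x|$ over the Kato class.

\begin{lemma}\label{lem:eikonal}
Let $\lambda_0>0$ and $m\ge1$. Let $U_1,\dots,U_m$ be smooth and supported in $B_L$, with $|\partial^\gamma U_j|\le\la x\ra^{-1-|\gamma|}$ for $|\gamma|\le2$. Then $E=G_0U_mG_0\cdots U_1G_0$ is dressed.
\end{lemma}

\begin{proof}
We use induction on $m$, and we may assume $x,y\in B_L$. Introduce polar coordinates $w=y+\rho\theta$ and put $u=G_0(\cdot,y)$. Define
\[
h_0=1,\qquad h_j(y+\rho\theta)=\int_0^\rho (U_jh_{j-1})(y+s\theta)\,ds,\qquad q_j=(\partial_\rho^2+\rho^{-2}\Delta_\theta)h_j .
\]
For $j\ge1$ we have $h_j=O(\rho)$, and so $(-\Delta-\lambda^2)(h_ju)=-(2i\lambda U_jh_{j-1}+q_j)u$ as distributions. With $\beta=i/(2\lambda)\in\A$ this gives
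\[
G_0(U_jh_{j-1}u)=\beta h_ju+\beta G_0(q_ju),
\]
first for $\Im\lambda>0$ and then on $J$ by dominated convergence. Therefore
\begin{equation}\label{eq:wkb}
E(\cdot,y)=\beta^mh_mu+\sum_{j=1}^m\beta^jE_j(q_ju),\qquad E_j=G_0U_m\cdots U_{j+1}G_0,\quad E_m=G_0 .
\end{equation}

The integral of $\la z\ra^{-1}\one_{B_L}$ over any line is $\lea1$, so $|h_j|\lea1$. An angular derivative of $U_i(z)$, $z=y+s\theta$, costs a factor $s/\la z\ra$. Applying $2AB\le A^2+B^2$ to the terms in which two different factors are differentiated, we obtain
\begin{equation}\label{eq:q}
|q_j(w)|\lea\frac{\one_{B_L}(w)}{\la w\ra^{2}}+\frac1{\rho^2}\int_0^\rho n(y+s\theta)s^2\,ds,\quad
n(z)=\one_{B_L}(z)\Big(\frac1{\la z\ra^3}+\frac1{\la z\ra^2|z-y|}\Big).
\end{equation}
In particular $|q_j|\lea L$. The last term in the bound for $q_j$, viewed as a measure in $w$, is a superposition of arclength measures on rays, with total weight $\int n\lea1$. Treating $|x-w|\le1/L$ by the pointwise bound, we conclude that for $L'=L^{C_1}$ with any fixed $C_1$,
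\begin{equation}\label{eq:kato}
\sup_{x\in\R^3}\int_{\rho\le L'}\frac{|q_j(w)|}{|x-w|}\,dw\lea1 .
\end{equation}
It follows that
\begin{equation}\label{eq:kato2}
\int_{\rho\le L'}\frac{|q_j(w)|}{|x-w||w-y|}\,dw\lea\min\Big(\frac1{|x-y|},\frac1{\la y\ra}\Big)\les\frac1{\la x\ra+\la y\ra}.
\end{equation}
Indeed, the bound $|x-y|^{-1}$ follows from \eqref{eq:kato} and the triangle inequality. For the bound $\la y\ra^{-1}$, use \eqref{eq:kato} where $\rho\ge\la y\ra/2$, and note that \eqref{eq:q} gives $|q_j|\lea\la y\ra^{-2}$ where $\rho\le\la y\ra/2$. Similarly $|h_m|\lea\min(1,\rho/\la y\ra)$.

Thus the first term of \eqref{eq:wkb} obeys \eqref{eq:dressed}. So do the terms $E_j(\vartheta(\rho/L')q_ju)$, by \eqref{eq:kato}, \eqref{eq:kato2}, and the induction hypothesis with $L'$ in place of $L$.

For $\rho\ge L'/2$ the function $h_j$ depends on $\theta$ only, and $q_j=\rho^{-2}\Delta_\theta h_j$ with $|\Delta_\theta h_j|\les L^4$. For $z\in B_L$, the integral $G_0((1-\vartheta(\rho/L'))q_ju)(z)$ has phase $\lambda(\rho+|z-w|)$, and $\partial_\rho(\rho+|z-w|)\ge1$. After one integration by parts in $\rho$ the amplitude is $\lambda^{-1}O(L^4\rho^{-3})\,d\rho\,d\theta$. So this integral and its $\lambda$-derivative are $O(L^4/L')$ in $\A$. The remaining factors of $E_j$ cost $L^{C(m)}$, and it suffices to take $C_1$ large.
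\end{proof}

Call $b$ an \emph{amplitude} if it is smooth, real, supported in $B_L$, and satisfies $|\partial^\gamma b|\les\la x\ra^{-\alpha_0-|\gamma|}$ for $|\gamma|\le2$. A \emph{self-energy} is a kernel
\[
\Sigma=\E\,(b\eta)G_0(b'\eta)=b\,\Gamma\,b',\qquad \Gamma(x,y)=\cov(x-y)G_0(x,y),
\]
where $b,b'$ are amplitudes.

\begin{lemma}\label{lem:dressed}
If $m\ge1$ and $\Sigma_1,\dots,\Sigma_m$ are self-energies, then $G_0\Sigma_1G_0\cdots\Sigma_mG_0$ is dressed.
\end{lemma}

\begin{proof}
Call $Q$ \emph{weak} if its kernel is supported in $\{|z-z'|\les1,\ |z|\les L\}$ and
\[
\|Q(z,z')\|_\A+\|\partial_\lambda Q(z,z')\|_\A\les\la z\ra^{-2}|z-z'|^{-1}.
\]
If $Q$ is weak and each of $K,K'$ is dressed or equal to $G_0$, then $KQK'$ is dressed. This is because
\[
\int_{|z|\les L}\frac{dz}{|x-z|\la z\ra^2}\lea1,\qquad \int_{|z|\les L}\frac{dz}{|x-z|\la z\ra^2|z-y|}\lea\frac1{\la x\ra+\la y\ra}.
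\]
If $\lambda_0=0$, every self-energy is weak, and we are done.

Let $\lambda_0>0$. The formula for the convolution of $G_0$ with a radial function gives $G_0\Gamma=\sigma G_0+\kappa$, where
\[
\sigma=\frac1\lambda\int_0^\infty\sin(\lambda s)e^{i\lambda s}\cov(s)\,ds,\qquad
\kappa(x,y)=\frac1{4\pi\lambda\rho}\int_\rho^\infty\sin(\lambda(\rho-s))e^{i\lambda s}\cov(s)\,ds
\]
and $\rho=|x-y|$. Here $\sigma,\sigma'\in\A$, while $\kappa$ and $\partial_\lambda\kappa$ are $O(\rho^{-1}\one_{[\rho\les1]})$ in $\A$. Hence
\[
G_0\Sigma=\sigma G_0U+\kappa U+G_0N,\qquad U=bb',\quad N=[b,\Gamma]b' .
\]
The potential $U$ is as in Lemma~\ref{lem:eikonal}, and $N$ is weak. A product of $U$ or $N$ with one or more factors $\kappa U$ is weak as well. So, up to powers of $\sigma$, our kernel is a sum of terms $Q_0G_0Q_1\cdots Q_lG_0$. Here $Q_0$ is a possibly empty product of factors $\kappa U$, and every other $Q_i$ is weak or is a potential $U$. By Lemma~\ref{lem:eikonal} and the first paragraph, $G_0Q_1\cdots Q_lG_0$ is dressed if $l\ge1$. If $Q_0$ is not empty, the whole term is $\lea\la x\ra^{-1}\la x-y\ra^{-1}$ and its derivative is $\lea1$, so it is dressed even when $l=0$.
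\end{proof}

\section{Moments of the Born series}

We use the theorem of Nash-Williams \cite{NW}: a loopless multigraph is a union of $k$ edge-disjoint forests if every nonempty set $S$ of vertices spans at most $k(|S|-1)$ edges.

\begin{lemma}\label{lem:graph}
Consider finitely many strings $(i_1,\dots,i_k,x)$, each consisting of indices from $\{1,\dots,N\}$ followed by a point of $\R^3$. Suppose that every index occurs exactly twice in total. To each occurrence of an index $i$ attach the factor
\[
\la n_i-n_{i'}\ra^{-1},\qquad \la n_i\ra^{-1},\qquad\text{or}\qquad \la n_i-x\ra^{-1},
\]
according as it is followed by an index $i'\ne i$, by $i$, or by a point $x$. Let $\Phi(n)$ be the product of all these factors. Then
\[
\sum_{n_1,\dots,n_N\in\Z^3\cap B_L}\Phi(n)\prod_{i=1}^N\la n_i\ra^{-1}\les(\log L)^N .
\]
\end{lemma}

\begin{proof}
Form a directed multigraph on $\{1,\dots,N\}\cup\{*\}$ with one edge for each of the $3N$ factors. A factor $\la n_i-n_{i'}\ra^{-1}$ gives an edge from $i$ to $i'$, and any other factor containing $n_i$ gives an edge from $i$ to $*$. There are no loops, and exactly three edges leave each $i$.

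A set $S$ containing $*$ therefore spans at most $3(|S|-1)$ edges. Suppose $*\notin S$ and $|S|\ge2$. Only the $2|S|$ edges attached to occurrences of elements of $S$ can lie in $S$. At least one of them leaves $S$, because every string ends. As $2|S|-1\le3(|S|-1)$, the graph is a union of three forests, and by counting edges these are spanning trees. Apply H\"older's inequality with exponents $3,3,3$. In each tree sum over the leaves successively, using $\sup_x\sum_{n\in B_L}\la n-x\ra^{-3}\les\log L$.
\end{proof}

A \emph{chain of order $m\ge1$ and size $R$} is a random kernel
\[
E=G_0\,(r_1^\delta w_{r_1})\,G_0\cdots(r_m^\delta w_{r_m})\,G_0,\qquad r_1,\dots,r_m\le R .
\]
If $L\ge2R$, then $r^\delta w_r=b\eta$ with an amplitude $b$, uniformly in $r\le R$. We consider products
\begin{equation}\label{eq:f}
f(\lambda)=\prod_iE_i^{(j_i)}(\lambda;x_i,y_i),\qquad j_i\in\{0,1\},
\end{equation}
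of chains of size $R$ whose orders add up to at most $n$.

\begin{lemma}\label{lem:moment}
Let $L\ge2R$ and $x_i,y_i\in B_L$. Let $\ell$ be a finite measure on $J$ which has norm at most $1$ as a functional on $\A$. Then $\E|\ell(f)|^q\lea1$ for every $q<\infty$, with constants depending on $n$ and $q$.
\end{lemma}

\begin{proof}
All moments of a polynomial of degree $n$ in Gaussian variables are comparable \cite[Theorem 5.10]{J}, so let $q=2$. Expand $\E\,\ell(f)\overline{\ell(f)}$ by Wick's rule, and fix a pairing of the integration variables.

First integrate out, inside $\ell$ and $\bar\ell$, all pairs which consist of consecutive variables of one chain. This produces self-energies. Every chain becomes a path from $x_i$ to $y_i$ through its remaining variables. By Lemma~\ref{lem:dressed}, each edge of the path is $G_0$ or is dressed. An edge is necessarily dressed if its two ends are paired with each other, or if it is the only edge of its path.

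Now bound $\ell$ and $\bar\ell$ by the product of the $\A$-norms of the edges. If $j_i=1$, the derivative falls on one edge of the path. If $j_i=0$, bound $\la x_i-y_i\ra$ by the sum of $\la z-z'\ra$ over the edges $(z,z')$. In either case we get finitely many terms, in each of which one edge of every path is \emph{marked}. The edges obey the following bounds:
\begin{itemize}
\item a marked edge is $\lea1+|z-z'|^{-1}$, and $\lea1$ if it is dressed;
\item an unmarked edge is $\lea|z-z'|^{-1}$, and $\lea\la z\ra^{-1}$ if its ends are paired.
\end{itemize}
Restrict each variable to a unit cube, and bound the covariances by a constant. Paired variables lie at distance $O(1)$, so we may label the $i$-th pair by a single lattice point $n_i$. Its two amplitudes contribute $\les\la n_i\ra^{-1}$. The local singularities $|z-z'|^{-1}$ are square integrable, and can be integrated out along each path. Finally, cut every path at its marked edge, and read the two halves as strings ending at $x_i$ and at $y_i$. What remains is the sum in Lemma~\ref{lem:graph}.
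\end{proof}

\begin{prop}\label{prop:chains}
Almost surely the following holds for all $\eps>0$ and $n,k\ge0$. Uniformly in $R$, in all products \eqref{eq:f} with $x_i,y_i\in\R^3$, and in all chains $E$ of size $R$ and order at most $n$,
\begin{equation}\label{eq:as}
\sup_J|f|+[f]\les R^\eps,\qquad \sup_{\lambda\in J}\ \sup_{x,y\in B_{2R}}|\partial_\lambda^kE(x,y)|\les R^{k+\eps}.
\end{equation}
In particular $\tn{E}\les R^\eps$.
\end{prop}

\begin{proof}
Take $\Lambda=R^{C_1}$, $L=R^{C_2}$, $h=R^{-C_3}$, where $1\ll C_1\ll C_2\ll C_3$ depend on $n$. We apply Lemma~\ref{lem:crude}, with errors measured in $\A(\R)$. By (a) and (b), $(1-\psi_\Lambda)f=O(1)$. By (a), $f=O(1)$ if $|x_i|,|y_i|\ge L^{1/2}$ for some $i$. Otherwise (c) and (d) give $\psi_\Lambda f=e^{i\lambda s}\psi_\Lambda\tilde f+O(1)$, where $s\in\R$ and $\tilde f$ is a product \eqref{eq:f} with all points in $h\Z^3\cap B_L$.

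Let $\chi_0$ be smooth, equal to $1$ on $J$, and supported in $\{|\lambda|\ge\lambda_0/2\}$. We are left with $R^{O(1)}$ random functions $F=\chi_0\psi_\Lambda\tilde f$. For each of them we must bound $\sup|F|$ and the supremum over $t,s$ of
\[
I(t,s)=|t|^{\frac12}\Big|\int e^{-it\lambda^2+is\lambda}F(\lambda)\,d\lambda\Big| .
\]
The diameter of the support of $F$ and its first four derivatives are $\les R^{O(1)}$. Let $C_3\ll C_4\ll C_5$. Then $I\les1$ if $|t|\le R^{-C_4}$. By stationary phase, $I\les\sup|F|+1$ if $|t|\ge R^{C_4}$. For the remaining $t$, integration by parts gives $I\les1$ if $|s|\ge R^{C_5}$. Hence, up to $O(1)$, it suffices to consider $R^{O(1)}$ deterministic values of $\lambda$, $t$ and $s$.

Each of these defines a functional of norm $O(1)$, to which Lemma~\ref{lem:moment} applies with $\lambda_0/2$ in place of $\lambda_0$. Chebyshev's inequality with large $q$ and the Borel--Cantelli lemma prove the first bound in \eqref{eq:as}.

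For $x,y\in B_{2R}$, the function $E(x,y)$ is the Fourier transform of a measure of mass $R^{O(1)}$ on an interval $[0,O(R)]$. Thus $\partial_\lambda^kE=E*R^{k+1}\phi_k(R\,\cdot)$ with a Schwartz function $\phi_k$. The second bound now follows from the first, applied with $\lambda_0/2$.
\end{proof}

\section{Summation of the Born series}\label{sec:sum}

Fix a sample for which Proposition~\ref{prop:chains} holds, and let $0<\eps<\min(1,\delta/20)$. Throughout this section $R$ is large, depending on $\eps$ and the sample. We begin with potentials in which every shell is small.

\begin{lemma}\label{lem:outer}
Let $w=\sum_{r\le R}\zeta_rw_r$ with complex $|\zeta_r|\le r^\delta R^{-\eps^2}$. Then $P=G_w$ exists, is analytic in the $\zeta_r$, and has the following properties.
\begin{enumerate}
\item[(a)] $\tn{P-G_0}\le1$.
\item[(b)] $|\partial_\lambda^k(P-G_0)(x,y)|\les_kR^k$ for $\lambda\in J$ and $x,y\in B_{2R}$.
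\item[(c)] $\big[\prod_{i\le n}(P-G_0)^{(j_i)}(x_i,y_i)\big]\les_n1$ for all $x_i,y_i$ and $j_i\in\{0,1\}$.
\item[(d)] If also $|\zeta_r|\le r^{\delta/2}$, then $|P-G_0|\les R^\eps\la\lambda\ra^{-\gamma}$, where $\gamma\in(0,1)$ depends only on $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $Y_l=(G_0w)^lG_0$ is a combination of chains of order $l$. The absolute values of the coefficients add up to $O((R^{-\eps^2}\log R)^l)$. By Proposition~\ref{prop:chains}, applied with $\eps^2/4$,
\[
\tn{Y_l}\les R^{-l\eps^2/2},\qquad |\partial_\lambda^kY_l|\les R^{k-l\eps^2/2}\ \text{ on }B_{2R}\times B_{2R},
\]
and any fixed product of factors $Y_l^{(j)}(x,y)$, $l\ge1$, has $[\,\cdot\,]\les1$.

Fix an even $m\ge 1+8\eps^{-2}$ and let $Z=(G_0w)^m=Y_{m-1}w$. On $L^\infty(B_{2R})$ we have $\|\partial_\lambda^kZ\|\les R^{k-1}$, and $\|Z\|\les R^{C(m)}\la\lambda\ra^{-1}$ by \eqref{eq:high}. Hence
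\[
(I+G_0w)^{-1}=\sum_{l<m}(-G_0w)^l(I-Z)^{-1}
\]
exists, and its $k$-th derivative is $O(R^{C(m)+k})$. By \eqref{eq:res2}, with $M=qm+3$,
\[
P-G_0=\sum_{1\le l<M}(-1)^lY_l-Q,\qquad Q=G_0wXwG_0,\quad X=(I+G_0w)^{-1}Z^qY_1 .
\]
On $B_{2R}\times B_{2R}$ we have $|\partial_\lambda^kX|\les R^{C(m)+k-q}$. If $k\le2<q$, one factor $Z$ is not differentiated, and we gain an additional $\la\lambda\ra^{-1}$. So $X$ and $\partial_\lambda X$ are $O(R^{C(m)-q})$ in $H^1(J)\subset\A$. For a large fixed $q$ it follows that $\|Q^{(j)}(x,y)\|_\A\les R^{-1}$ for all $x,y$, and that $|\partial^k_\lambda Q|\les R^k$ on $B_{2R}\times B_{2R}$. Together with \eqref{eq:module} this proves (a)--(c).

For (d) let $|\lambda|$ be large. Split $w=w'+w''$, where $w'$ collects the terms with $r\le|\lambda|^c$. If $c$ is a small absolute constant, then $|G_{w'}-G_0|\les|\lambda|^{-1/2}$ by \eqref{eq:high}. Part (a) applies to $w'+\zeta w''$ for $|\zeta|\le|\lambda|^{c\delta/2}R^{-\eps^2}$. So Schwarz's lemma gives $|G_w-G_{w'}|\le2R^{\eps^2}|\lambda|^{-c\delta/2}$; if the radius is less than $1$, this already follows from (a).
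\end{proof}

The next lemma is the induction step. In it the exponent $C$ depends only on $\delta$.

\begin{lemma}\label{lem:step}
Let $U=V_R$, or $U=V_R-V_r$ with $r\le R$. Suppose that $G_U$ exists and that $\tn{G_U-G_0}\le R^\eps$. Then $\G_\zeta=G_{U+\zeta w_R}$ exists and is analytic for $|\zeta|\le R^{\delta-7\eps}$, and
\begin{enumerate}
\item[(a)] $\tn{\G_\zeta-G_0}\les R^{C\eps}$ and $\tn{\G_1-\G_0}\les R^{C\eps-\delta}$;
\item[(b)] $|\partial_\lambda^k(\G_\zeta-G_0)(x,y)|\les_kR^{(1+C\eps)k+C\eps}$ for $\lambda\in J$ and $x,y\in B_{2R}$;
\item[(c)] $\dn{\G_0-G_0}\les R^{C\eps}$ and $\dn{\G_1-\G_0}\les R^{C\eps-\delta/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $U=v+w$, where $w$ is the sum of those shells $w_{r'}$ of $U$ with $r'\ge R^\eps$. Then $v$ is supported in $B=B_{2R^\eps}$ and $\|v\|_{C^1}\les1$. Lemma~\ref{lem:outer} applies to $P_\zeta=G_{w+\zeta w_R}$ for $|\zeta|\le R^{\delta-\eps}$. By Schwarz's lemma,
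\[
\|(P_\zeta-P_0)v\|_{\infty\to\infty}\les|\zeta|R^{3\eps-\delta}.
\]
By hypothesis, $(I+P_0v)^{-1}=I-G_Uv$ has norm $\les R^{3\eps}$. So for $|\zeta|\le R^{\delta-7\eps}$ the inverse $S=(I+P_\zeta v)^{-1}$ exists and has norm $\les R^{3\eps}$.

Now \eqref{eq:res1} gives $|\G_\zeta-P_\zeta|\les R^{C\eps}\la x\ra^{-1}\la y\ra^{-1}$ and $|\partial_\lambda\G_\zeta|\les R^{C\eps}$. This is the first half of (a), and the second half follows by Schwarz's lemma. Part (b) follows by induction on $k$ from the last identity in \eqref{eq:res1} and Lemma~\ref{lem:outer}(b).

For (c) let $|\zeta|\le R^{\delta/2}$ and $P=P_\zeta$. By Lemma~\ref{lem:outer}(d) and \eqref{eq:high},
\[
\|(Pv)^2\|_{\infty\to\infty}\les R^{C\eps}\la\lambda\ra^{-\gamma}.
\]
Choose $n$ in \eqref{eq:res2} large in terms of $\gamma$. Then $|X_n|+|\partial_\lambda X_n|\les R^{C\eps}\la\lambda\ra^{-1}$ on $B\times B$, and so $\|X_n\|_\A\les R^{C\eps}$ there. Insert \eqref{eq:res2} into the last identity of \eqref{eq:res1}, and substitute
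\[
P(z,z')=G_0(z,z')+\la z-z'\ra^{-1}(P-G_0)^{(0)}(z,z'),\qquad \partial_\lambda P=\partial_\lambda G_0+(P-G_0)^{(1)}.
\]
Then $(\G_\zeta-G_0)(x,y)$ and $\partial_\lambda\G_\zeta(x,y)$ become finite sums of integrals over powers of $B$. Each integrand is a product of at most $2n+1$ factors $(P-G_0)^{(j)}$ and of an element of $\A$, whose norm has integral $O(R^{C\eps})$. Lemma~\ref{lem:outer}(c) and \eqref{eq:module} give $\dn{\G_\zeta-G_0}\les R^{C\eps}$. Finally, apply Schwarz's lemma to each of the functionals defining $\dn{\,\cdot\,}$.
\end{proof}

Choose $\eps$ so that $C\eps<\delta/4$. For large $r$ we may start from $U=V_r-V_r=0$ and apply Lemma~\ref{lem:step}(a) with $R=r,2r,4r,\dots$. The increments add up to $O(r^{-\delta/2})$, so the hypothesis is preserved. Hence the limit
\begin{equation}\label{eq:tail}
G^r=\lim_{R\to\infty}G_{V_R-V_r}\quad\text{exists in }\tn{\,\cdot\,},\qquad \tn{G^r-G_0}\les r^{-\delta/2}.
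\end{equation}

\section{Spectral theory}\label{sec:spec}

It remains to restore the inner part $V_r$. For $\alpha\le1$, Kato's theorem on the absence of embedded eigenvalues is not available. We show instead that an obstruction imposes infinitely many conditions on the potential. The principle that such conditions are counted by the multiplicity of the continuous spectrum appears in \cite{AHM}.

\begin{prop}\label{prop:spec}
Almost surely, $I+G^r(\lambda)V_r$ is invertible on $L^\infty$ for all large $r$ and all $\lambda\in J$.
\end{prop}

\begin{proof}
Call $r$ \emph{admissible} if the limit in \eqref{eq:tail} exists. Neither this property nor $G^r$ changes if we add to $V$ a function supported in $B_{r/2}$. The kernel $G^r$ is symmetric and $C^1$ in $\lambda$, and it is a right inverse of $H-V_r-\lambda^2$. The operator $G^rV_r$ is compact on $L^\infty$. For $\lambda>0$ the kernel $\Im G^r$ is positive semidefinite.

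By the resolvent identity, the space $\mathcal O(\lambda)=G^r(\lambda)L^\infty_{\mathrm{comp}}$ of outgoing functions does not depend on the admissible $r$. Hence neither does
\[
\mathcal N(\lambda)=\ker(I+G^r(\lambda)V_r)=\{u\in\mathcal O(\lambda):(H-\lambda^2)u=0\}.
\]
A function $G^r(\lambda)h$ lies in $\mathcal O(-\lambda)$ if and only if $(\Im G^r)h=0$. We must show that almost surely $\mathcal N(\lambda)=0$ for all $\lambda\ge\lambda_0$. If $\lambda_0>0$ it can be decreased, so it suffices to treat $\lambda>\lambda_0$ and, if $\lambda_0=0$, the point $\lambda=0$.

Let $\mathcal C$ be the countable set of functions $a\,(\cov*h)$, where $h$ runs through a dense sequence of real test functions. Let $S$ be the real span of finitely many elements of $\mathcal C$. Then $V=V'+g$, where $g$ is a nondegenerate Gaussian vector in $S$, independent of $V'$. So a measurable set of potentials has probability zero if it meets every translate of $S$ in a Lebesgue null set. The sets used below are analytic, and hence measurable.

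\smallskip
\emph{Step 1.} Let $S$ consist of functions supported in $B_{r/2}$, and let $r$ be admissible. Define a $C^1$ map $F:S\times(\lambda_0,\infty)\times C(B_r)\to C(B_r)^2$ by
\[
F(g,\lambda,u)=\big(u+G^r(\lambda)(V_r+g)u,\ \ (\Im G^r(\lambda))(V_r+g)u\big).
\]
Let $\mathcal B_{r,S}$ be the set of $V$ for which $r$ is admissible and $F$ has a zero $(0,\lambda,u)$ with $\dim_\R\ker dF<\dim S$. We claim that $\mathcal B_{r,S}$ has probability zero.

The first component of $dF$ is Fredholm. Hence $dF$ has closed range, and $\|p\|\les\|dF\,p\|+\|\pi p\|$, where $\pi$ is a projection onto $\ker dF$. Therefore $\pi$ is bi-Lipschitz on the zero set of $F$ near any given zero. The zeros with $\dim_\R\ker dF<\dim S$ are thus covered by countably many Lipschitz images of subsets of $\R^{\dim S-1}$. Their projection to $S$ is null, and the claim follows.

\smallskip
\emph{Step 2.} Suppose $0\ne u\in\mathcal N(\lambda)$ with $\lambda>\lambda_0$. We show that $V$ lies in one of the countably many sets $\mathcal B_{r,S}$. Since $\int V_r|u|^2$ is real and $\Im G^r\ge0$, we have $(\Im G^r)V_ru=0$. So $(0,\lambda,u)$ is a zero of $F$.

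Let $n=\dim\mathcal N(\lambda)$ and $m=2n+2$. As $\Im G_0$ has infinite rank, \eqref{eq:tail} shows that $\Im G^r$ has rank at least $m+n$ for large $r$. By the Fredholm alternative there are linearly independent bounded functions $f_1,\dots,f_m$ with
\[
f_i+G^rV_rf_i=(\Im G^r)\phi_i,\qquad \phi_i\in C_c^\infty .
\]
They solve $(H-\lambda^2)f_i=0$. Suppose that $g\in C_c^\infty$ and
\begin{equation}\label{eq:lin}
(H-\lambda^2)\dot u=-gu\qquad\text{for some }\dot u\in\mathcal O(\lambda)\cap\mathcal O(-\lambda).
\end{equation}
Then $\dot u=G^rh$ with $h=-gu-V_r\dot u$ and $(\Im G^r)h=0$. Hence $\int f_ih=-\int f_iV_r\dot u$, that is, $\int f_igu=0$ for all $i$.

The functionals $g\mapsto\int f_igu$ are linearly independent on $\mathcal C$. Indeed, if a combination $f$ of the $f_i$ gives zero, then $\cov*(afu)=0$. Now $afu=O(\la x\ra^{-1-\alpha})$ lies in $L^2$, and $\hat\cov\ne0$ almost everywhere. So $f$ vanishes on the open set $\{u\ne0\}$, and $f=0$ by unique continuation. We can therefore choose $g_1,\dots,g_m\in\mathcal C$ so that the matrix $(\int f_ig_ju)$ is invertible. No nonzero $g$ in their real span $S$ satisfies \eqref{eq:lin}, and this statement does not involve $r$.

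Increase $r$ until $S$ is supported in $B_{r/2}$. If $(g,0,\dot u)\in\ker dF$, then $\dot u$ extends to a solution of \eqref{eq:lin}. Here we use that, by positivity, $(\Im G^r)h$ vanishes identically once it vanishes on the support of $h$. So $g=0$ and $\dot u\in\mathcal N(\lambda)$. Thus $\dim_\R\ker dF\le2n+1<\dim S$, as required.

\smallskip
\emph{Step 3.} Let $\lambda=0$, and write $\mathcal N_V$ for $\mathcal N(0)$. Suppose $\dim\mathcal N_V=n\ge1$. Take a real $0\ne u\in\mathcal N_V$ and, as above, $g\in\mathcal C$ with $\int gu^2\ne0$. We claim that $\dim\mathcal N_{V+sg}<n$ for all small $s\ne0$. Otherwise, by compactness, there are nonzero $s_j\to0$ and $u_j\in\mathcal N_{V+s_jg}$ with $u_j\to u$. The symmetry of $G^r(0)$ gives $s_j\int gu_ju=0$, a contradiction. For fixed $n$ and $g$, the potentials with $\dim\mathcal N_V=n$ for which the claim holds meet every line in direction $g$ in a countable set. So they have probability zero.
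\end{proof}

\section{The proof of Theorem~\ref{thm:disp} and Proposition~\ref{prop:fail}}

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
It suffices to consider $\lambda_0=1,\frac12,\frac13,\dots$ and, if $\alpha>1$, $\lambda_0=0$. Fix a large $r$. By \eqref{eq:high} and \eqref{eq:tail}, $\|(G^rV_r)^2\|_{\infty\to\infty}\to0$ as $|\lambda|\to\infty$. So the inverses in Proposition~\ref{prop:spec} are bounded uniformly on $J$. The same is then true of $(I+G_{V_R-V_r}V_r)^{-1}$ for all large $R$. By \eqref{eq:res1}, $G_{V_R}$ exists and $\tn{G_{V_R}-G_0}\les1$ for these $R$.

Thus Lemma~\ref{lem:step} applies with $U=V_R$ for every $\eps$ and all large $R$. Summing over $R$, we obtain a limit $G=\lim G_{V_R}$ with
\begin{equation}\label{eq:G}
\tn{G-G_{V_R}}\to0,\qquad \tn{G-G_0}+\dn{G-G_0}<\infty .
\end{equation}

Let $H_R=-\Delta+V_R$, let $f,g\in C_c^\infty$, and let $\lambda_0^2<E_1<E_2$. The functions
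\[
(z-E_1)^2(z-E_2)^2\la(H_R-z)^{-1}f,g\ra
\]
are continuous on the closed upper half-disc with diameter $[E_1,E_2]$. They converge uniformly on the diameter by \eqref{eq:G}. They also converge uniformly on the arc, where $|z-E_1||z-E_2|=(E_2-E_1)\Im z$, because $\|V-V_R\|_\infty\to0$. By the maximum principle, $\la(H-z)^{-1}f,g\ra$ extends continuously to $(E_1,E_2)$, with boundary values given by $G$. This proves (i).

For (ii) take $\lambda_0>0$ so small that $\chi(\lambda^2)$ is supported in $J$. For (iii) take $\lambda_0=0$ and $\chi=1$. Put $\phi(\lambda)=\chi(\lambda^2)\psi_\Lambda(\lambda)$. Then $\phi$ and $\phi'$ are bounded in $\A(\R)$, uniformly in $\Lambda\ge1$. The negative spectrum of $H$ is discrete, so $P_c=\one_{(0,\infty)}(H)$ by (i). By Stone's formula, the kernel of $e^{-itH}\phi(\sqrt H)P_c-e^{-itH_0}\phi(\sqrt{H_0})$ is
\[
\frac1{\pi i}\int_\R e^{-it\lambda^2}\phi\,(G-G_0)\,\lambda\,d\lambda=-\frac1{2\pi t}\int_\R e^{-it\lambda^2}\partial_\lambda\big(\phi\,(G-G_0)\big)\,d\lambda .
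\]
This is $\les|t|^{-3/2}\dn{G-G_0}$. The free term is $O(|t|^{-3/2})$ too, since $\phi(\sqrt{H_0})$ is bounded on $L^1$ uniformly in $\Lambda$. Now let $\Lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fail}]
The mechanism is that a rapidly oscillating potential homogenizes to a negative constant, cf.~\cite{Ba}. Take $|x_k|\to\infty$ and $g=g_k=a(x_k)$. A translation and a dilation transform $g^{-2}H$ into
\[
\tilde H_k=-\Delta+a_k\eta_k,\qquad a_k(x)=g^{-1}a(x_k+x/g),\quad \eta_k(x)=g^{-1}\eta(x_k+x/g).
\]
They do not change the constant in \eqref{eq:disp}. Since $\alpha<1$, we have $a_k\to1$ locally in $C^\infty$.

Let $\phi_k=(1-\Delta)^{-1}\eta_k$. Then $\E\phi_k^2=O(g)$, and
\[
\E\,\partial_i\phi_k(x)\partial_j\phi_k(0)=(2\pi)^{-3}\int e^{ix\cdot\xi/g}\,\frac{\xi_i\xi_j\,\hat\cov(\xi)}{(g^2+|\xi|^2)^2}\,d\xi .
\]
This covariance is bounded and tends to $0$ for $x\ne0$. Its trace at $x=0$ tends to $\sigma_0=(2\pi)^{-3}\int|\xi|^{-2}\hat\cov>0$. By Wick's rule, local integrals of $|\nabla\phi_k|^2$ and $|\nabla\phi_k|^4$ have variances tending to $0$. Put $\Psi_k=a_k\phi_k$. Along a subsequence the following then hold almost surely and locally in $x$: $\nabla\Psi_k$ is bounded in $L^4$, $\Psi_k\to0$ uniformly, and
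\[
Q_k:=\Delta\Psi_k+a_k\eta_k-|\nabla\Psi_k|^2\rightharpoonup-\sigma_0\quad\text{weakly in }L^2 .
\]
Let $f\in L^2$, $z=\pm i$, and $v_k=e^{\Psi_k}(\tilde H_k-z)^{-1}f$. Then
\[
-\operatorname{div}(e^{-2\Psi_k}\nabla v_k)+e^{-2\Psi_k}(Q_k-z)v_k=e^{-\Psi_k}f .
\]
By Caccioppoli's inequality, $v_k$ is bounded in $H^1_{\mathrm{loc}}$. Every limit point lies in $L^2$ and solves $(H_0-\sigma_0-z)v=f$. So $\tilde H_k\to H_0-\sigma_0$ in the weak, and hence in the strong, resolvent sense.

If \eqref{eq:disp} held, it would pass to the limit operator $e^{-itH_0}\one_{(\sigma_0,\infty)}(H_0)$, and so it would hold for $e^{-itH_0}\one_{[0,\sigma_0]}(H_0)$. But the kernel of the latter is continuous, and on the diagonal it is a nonzero multiple of $\int_0^{\sigma_0}e^{-itE}\sqrt E\,dE$. This is of size $|t|^{-1}$ for large $t$.
\end{proof}

\section{The proof of Theorem~\ref{thm:wave}}

Complex conjugation exchanges $W_+$ and $W_-$, so we treat $W_-$. Fix $\chi\in C_c^\infty(0,\infty)$, and take $\lambda_0>0$ with $\chi(\lambda^2)$ supported in $J$. Thus $\delta=\alpha-\frac12$. Let $W^R$ be the wave operator $W_-$ of $H_R=-\Delta+V_R$. For real, smooth, compactly supported potentials we use the classical facts that the wave operators exist, are complete, and are given by the stationary formula \cite{I}.

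\begin{prop}\label{prop:incr}
For $1\le p\le\infty$ and small $\eps>0$,
\[
\|(W^{2R}-W^R)\chi(H_0)\|_{p\to p}\les R^{3|\frac1p-\frac12|-\delta+C\eps}.
\]
\end{prop}

\begin{proof}
Let $U_\zeta=V_R+\zeta w_R$ with $|\zeta|\le R^{\delta-7\eps}$. Let $\G_\zeta$ be as in Lemma~\ref{lem:step}, and define the analytic family
\[
T_\zeta=-\frac2\pi\int_0^\infty G_0\,(U_\zeta-U_\zeta\G_\zeta U_\zeta)\,(\Im G_0)\,\chi(\lambda^2)\lambda\,d\lambda .
\]
For real $\zeta$ the stationary formula says that $T_\zeta=(W_\zeta-I)\chi(H_0)$, where $W_\zeta$ is the wave operator of $U_\zeta$.

\smallskip
\emph{A crude bound for complex $\zeta$.} The kernel $T_\zeta(x,y)$ is an integral over $z,z'\in B_{2R}$ of oscillatory integrals with phases $\lambda(|x-z|\pm|z'-y|)$. Integrate by parts in $\lambda$ and use Lemma~\ref{lem:step}(b). For every $k$ this gives
\begin{equation}\label{eq:T}
|T_\zeta(x,y)|\les_k\frac{R^{C}}{\la x\ra\la y\ra}\Big\la\frac{|x|-|y|}{R^{1+C\eps}}\Big\ra^{-k},
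\end{equation}
with $C$ independent of $k$. For $|x|\ge4R$, each angular derivative in $x$ costs one further factor $R$, and similarly in $y$. By Schur's test, $\|T_\zeta\|_{p\to p}\les R^{C'}$.

\smallskip
\emph{A sharp bound for real $\zeta$.} Let $\varrho=R^{1+(C+1)\eps}$. We claim that
\begin{equation}\label{eq:rows}
\|T_\zeta(x,\cdot)\|_2+\|T_\zeta(\cdot,x)\|_2\les\frac{\varrho}{\varrho+|x|}.
\end{equation}
The operator $W_\zeta$ is an intertwining isometry and $\|U_\zeta\|_\infty\les1$. Hence $T_\zeta$ and $T_\zeta^*$ map $L^2$ to $H^2$ with norm $O(1)$. Let $u=T_\zeta f$ or $u=T_\zeta^*f$, with $\|f\|_2=1$. Then $\|u\|_\infty\les1$, which settles the case $|x|\le\varrho$.

For $s=|x|\ge\varrho$, let $\Pi$ project onto the spherical harmonics of degree at most $\varrho$. By the trace inequality,
\[
|\Pi u(x)|\les\varrho\,\|u(s\,\cdot)\|_{L^2(\Sph^2)}\les\varrho s^{-1}\|u\|_{H^1}.
\]
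By \eqref{eq:T} with $l$ angular derivatives, $|(I-\Pi)u(x)|\les R^{C'}(R/\varrho)^ls^{-1}$, where $C'$ does not depend on $l$. Taking $l$ large proves \eqref{eq:rows}.

By \eqref{eq:T}, the region $||x|-|y||\ge\varrho$ contributes $O(1)$ to Schur's test. For fixed $x$, the remaining $y$ fill a volume $\les\varrho(\varrho+|x|)^2$. By Cauchy--Schwarz and \eqref{eq:rows}, $T_\zeta$ therefore has norm $\les\varrho^{3/2}$ on $L^1$ and on $L^\infty$. Interpolation with the $L^2$ bound gives
\[
\|T_\zeta\|_{p\to p}\les M:=\varrho^{3|\frac1p-\frac12|}\qquad\text{for real }\zeta .
\]

\smallskip
\emph{Conclusion.} Apply the two-constants theorem in the upper and lower halves of the disc $|\zeta|\le R^{\delta-7\eps}$. Seen from a point $\zeta$ in the concentric disc of half the radius, the arc has harmonic measure $\les|\Im\zeta|R^{7\eps-\delta}$. It follows that $\|T_\zeta\|_{p\to p}\les M$ for $|\zeta|\le R^{\delta-7\eps}/\log R$. By Schwarz's lemma, $\|T_1-T_0\|_{p\to p}\les MR^{7\eps-\delta}\log R$.
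\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
By Proposition~\ref{prop:incr}, $W^R\chi(H_0)$ converges in the operator norm of $L^p$ for all $p$ in the range \eqref{eq:range}, and in particular for $p=2$. As $\chi$ is arbitrary, $W^R$ converges strongly on $L^2$ to an isometry $W$. Since $\|V-V_R\|_\infty\to0$, we have $e^{-itH}W=We^{-itH_0}$. If $f=\chi(H_0)f$, then
\begin{align*}
\|Wf-e^{itH}e^{-itH_0}f\|_2&=\|(W-I)e^{-itH_0}f\|_2\\
&\le\|(W-W^R)\chi(H_0)\|\,\|f\|_2+\|(W^R-I)e^{-itH_0}f\|_2 .
\end{align*}
Let first $t\to-\infty$ and then $R\to\infty$. This shows that $W_-$ exists and equals $W$, and \eqref{eq:range} follows. For real $\chi$, norm convergence lets us pass to the limit in $W^R\chi^2(H_0)(W^R)^*=\chi^2(H_R)$. Hence $WW^*=\one_{(0,\infty)}(H)=P_c$, which is completeness.

Finally, the distorted plane waves of $H_R$ are
\[
e_R(x,\xi)=\lim_{s\to\infty}4\pi s\,e^{-is|\xi|}\,G_{V_R}(|\xi|;x,-s\hat\xi).
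\]
For large $R$ they have all the properties listed in the theorem, with $H_R$ and $W^R$ in place of $H$ and $W_-$. By \eqref{eq:G} they converge uniformly on $\R^3\times\{|\xi|\ge\lambda_0\}$, and the limit $e$ inherits these properties.
\end{proof}

\end{document}
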